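# Matrix Norm and Eigenvalue Minimization in $n^{1/3}$ Linear Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We minimize the Schatten $p$-norm over an affine space of $n\times n$ matrices to relative error $\epsilon$ with $O_p\big(n^{|p-2|/(2p+|p-2|)}\log^2(n/\epsilon)\big)$ linear system solves, for every $1<p<\infty$. For the operator and nuclear norms we need $\widetilde O(n^{1/3}\epsilon^{-2/3})$ solves. For the largest eigenvalue we need $\widetilde O((R/\epsilon)^{2/3})$ solves, where $R$ is the Frobenius distance to a solution. Interior-point methods use about $\sqrt n$ solves on these problems, and our exponents match the best ones known for vectors. The algorithm pairs momentum-damped Monteiro–Svaiter acceleration with a new oracle. Existing oracles need a stable Hessian, which fails for matrices. Ours needs stability only along the line on which it moves, where theorems of Stahl and Heinävaara reduce the question to the commutative case.

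## 1 Introduction

Let $\mathcal A$ be an affine space of real symmetric $n\times n$ matrices, $n\ge2$, parallel to a subspace $\mathcal L$. We study
$$\min_{X\in\mathcal A}\|X\|_p\qquad\text{and}\qquad \min_{X\in\mathcal A}\ \lambda_{\max}(X)+\langle C,X\rangle, \tag{1}$$
where $\|X\|_p$ is the $\ell_p$ norm of the eigenvalues. The first problem includes operator norm approximation ($p=\infty$) and nuclear norm minimization ($p=1$). Rectangular matrices reduce to symmetric ones by the usual block dilation. The second problem is the dual of a semidefinite program with a trace constraint.

We count linear systems. A *solve* takes an orthogonal $U$, weights $\omega_{ij}=\omega_{ji}>0$ and a symmetric $M$, and returns
$$\arg\min_{Z\in\mathcal L}\ \langle M,Z\rangle+\frac12\sum_{i,j}\omega_{ij}(U^\top ZU)_{ij}^2. \tag{2}$$
The Newton system of the log-determinant barrier is the case $\omega_{ij}=1/(s_is_j)$, where $s_i$ are the eigenvalues of the slack matrix. Interior-point methods handle (1) with $O(\sqrt n\log(n/\epsilon))$ Newton systems [25, 11].

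For diagonal matrices, the first problem is $\ell_p$ regression, and $\sqrt n$ is known to be improvable. Width reduction gives $n^{1/3}\mathrm{poly}(1/\epsilon)$ solves for $p\in\{1,\infty\}$, up to logarithms [9, 8], and the dependence on accuracy is now $\epsilon^{-2/3}$ [10, 6]. For $1<p<\infty$, following [3], Adil et al. [1] reach high accuracy with $\widetilde O_p(n^{\theta(p)})$ solves, where
$$\theta(p)=\frac{|p-2|}{2p+|p-2|}<\frac13 .$$
Monteiro–Svaiter (MS) acceleration [22] gives a second route to these exponents [6, 15].

These results exploit the fact that a small step changes each coordinate's weight only a little. For matrices, a small step also rotates the eigenvectors, which can increase the curvature in some directions by an unbounded factor. To our knowledge, it has remained open whether the vector exponents hold for (1).

### 1.1 Our contributions

We show that they do; see Table 1.

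| Problem | Earlier methods | This paper |
|---|---|---|
| Schatten $p$-norm, $p>4$ or $1<p<4/3$ | $\widetilde O(\sqrt n)$ | $\widetilde O_p(n^{\theta(p)})$ |
| Operator and nuclear norms | $\widetilde O(\min\{\sqrt n,\ n^{2/5}\epsilon^{-4/5}\})^\dagger$ | $\widetilde O(n^{1/3}\epsilon^{-2/3})$ |
| Largest eigenvalue | $\widetilde O(\min\{\sqrt n,\ (R/\epsilon)^{4/5}\})^\dagger$ | $\widetilde O((R/\epsilon)^{2/3})$ |

*Table 1. Numbers of linear systems, with $\widetilde O$ hiding logarithmic factors. Error is relative in the first two rows and additive in the third. $^\dagger$The second entry is the rate of generic third-order methods [4, 24] applied to a softmax.*

Our outer loop (Section 2) rests on the momentum damping idea of Carmon, Hausler, Jambulapati, Jin and Sidford [5]. It commits to a regularization level before calling the oracle, and shortens the update if the oracle needed more regularization. No oracle call is discarded.

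Our oracle (Section 3) follows a path of proximal points with Newton's method. Its analysis compares the Hessians at $X$ and $X+Z$ only in the direction $Z$. Such a comparison involves just two matrices, and we show that it holds exactly as it does for vectors.

Section 4 derives the bounds in Table 1 and extends the eigenvalue bound to hyperbolic polynomials. All algorithms are deterministic.

### 1.2 Limitations and outlook

We bound the number of solves and eigendecompositions in exact arithmetic. This need not improve the running time on dense instances, where interior-point methods amortize their linear algebra [14]. For $p\in\{1,\infty\}$ we improve on $\sqrt n$ only when $\epsilon\gg n^{-1/4}$, as in the vector case.

We prove no lower bound. However, a smaller exponent of $n$ would also improve the known bounds for $\ell_p$ regression.

For vectors, Lewis weights replace $n$ by $\dim\mathcal L$ [15]. We leave the matrix analogue open.

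### 1.3 Additional related work

**Matrix problems.** Nesterov's smoothing [23] minimizes the largest eigenvalue in $\widetilde O(R/\epsilon)$ gradient steps. Reweighted least squares is a standard method for low-rank recovery [12]. Manoj and Patel [20] apply MS acceleration to regression with block norms, where the blocks are fixed and do not rotate.

**The range $4/3\le p\le4$.** For $2<p\le4$, operator monotonicity of $t^{(p-2)/2}$ gives the Hessian comparison that vector methods use. Our theorem covers this range and its dual, but the obstacle we remove lies outside it.

**Borrowed techniques.** Karimireddy, Stich and Jaggi [16] prove linear convergence of Newton's method under a directional stability condition, and Lemma 1 is a local, regularized form of their argument. Li and Cevher [19] use self-concordant-like behavior of the quantum log-partition function along lines to analyze exponentiated gradient descent. Damping is combined with ball oracles in [7]. Our decreasing-regularization reduction is in the style of [2], and the dual treatment of $p<2$ follows [1].

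## 2 Acceleration with damped momentum

In Sections 2 and 3.2, $\mathcal A$ is any Euclidean affine space and $f:\mathcal A\to\mathbb R$ is convex and $C^2$. Gradients and Hessians are taken within $\mathcal L$. For matrices, the unmarked norm $\|\cdot\|$ is the Frobenius norm.

**Definition 1 (Oracle).** A *$(\lambda',m)$-oracle* maps $y\in\mathcal A$ to a pair $(\tilde x,\lambda)$ with $\lambda\ge\lambda'$ such that

- (a) $\|\nabla f(\tilde x)+\lambda(\tilde x-y)\|\le\lambda m/2$;
- (b) $\|\tilde x-y\|\le7m$;
- (c) if $\lambda>\lambda'$, then $\|\tilde x-y\|\ge m$.

Property (a) is an additive form of the MS condition, and (c) is a movement bound in the sense of [5].

> **Algorithm 1: Damped acceleration**
>
> **Input:** $x_0\in\mathcal A$, bounds $\Delta,R>0$, momentum $\tau\in(0,1]$.
>
> Set $\lambda'=2\Delta/(\tau R)^2$, $m=R\tau^{3/2}/2$, $T=\lceil32/\tau\rceil$ and $v_0=x_0$.
>
> For $t=0,\dots,T-1$:
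> 1. $y_t=(1-\tau)x_t+\tau v_t$.
> 2. Call a $(\lambda',m)$-oracle at $y_t$ to get $(\tilde x_t,\lambda_t)$. Set $\gamma_t=\lambda'/\lambda_t$.
> 3. $x_{t+1}=(1-\gamma_t)x_t+\gamma_t\tilde x_t$.
> 4. $v_{t+1}=v_t-\nabla f(\tilde x_t)/(\tau\lambda_t)$.
>
> **Return** the point of smallest $f$ among $x_0,\dots,x_T$.

**Theorem 1.** *Suppose $u\in\mathcal A$ satisfies $\|x_0-u\|\le R$ and $f(x_0)-f(u)\le\Delta$. Then Algorithm 1 returns $x$ with $f(x)-f(u)\le\Delta/8$. Moreover, every ball $B(y_t,7m)$ lies in $B(x_0,132R/\sqrt\tau)$.*

**Proof sketch.** We track $f(x_t)-f(u)+\Delta\|v_t-u\|^2/R^2$, which starts at most $2\Delta$. An undamped step lowers it by $\Omega(\tau\Delta)$ as long as the error exceeds $\Delta/8$. A damped step lowers it by the same order because of the movement bound, however small $\gamma_t$ is. Hence $O(1/\tau)$ steps suffice. Appendix A gives the proof.

## 3 An oracle for spectral functions

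### 3.1 Why oracles from prior work do not apply

Let $X=U\,\mathrm{diag}(\xi)U^\top$ and let $\varphi$ be $C^2$. Then $f=\operatorname{tr}\varphi(\cdot)$ is $C^2$, and [18]
$$\nabla^2f(X)[Z,Z]=\sum_{i,j}\frac{\varphi'(\xi_i)-\varphi'(\xi_j)}{\xi_i-\xi_j}\,(U^\top ZU)_{ij}^2, \tag{3}$$
where the quotient means $\varphi''(\xi_i)$ if $\xi_i=\xi_j$.

MS oracles for $\ell_p$ regression use a bound of the form $\nabla^2f(X')\preceq c\,\nabla^2f(X)+c'\|X'-X\|^{p-2}I$. Consider
$$X_\delta=\begin{pmatrix}g&\delta\\ \delta&0\end{pmatrix},\qquad Z=\begin{pmatrix}0&0\\0&1\end{pmatrix}.$$
For $f=\|\cdot\|_p^p$ with $p>4$ and $g=1$, formula (3) gives curvature $0$ in direction $Z$ at $X_0$. At $X_\delta$ it gives $(2p+o(1))\delta^2$, which is much larger than $\delta^{p-2}$. So the bound fails.

For $f=\ln\operatorname{tr}e^X$, fix $\delta>0$ and let $g\to\infty$. The two curvatures are at most $e^{-g}$ and $(2+o(1))\delta^2/g^3$. Thus the multiplicative Hessian stability required in [6] fails at every radius.

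### 3.2 A Newton oracle under line stability

In these examples the curvature jumps in a direction other than the direction of motion. This suggests a weaker requirement.

**Definition 2 (Line stability).** The function $f$ is *$(r,\rho)$-line-stable* if, for all $x\in\mathcal A$ and $z\in\mathcal L$ with $\|z\|\le r$,
$$\nabla^2f(x+z)[z,z]\le3\,\nabla^2f(x)[z,z]+\rho\|z\|^2 .$$

The property is preserved by adding a convex quadratic, decreasing $r$ or increasing $\rho$.

Write $\Phi_\lambda=f+\frac\lambda2\|\cdot-y\|^2$. Fix $\kappa\ge1$ and operators $Q(x)$ with $\nabla^2f(x)\preceq Q(x)\preceq\kappa\nabla^2f(x)$. A *Newton step on $\Phi_\lambda$* is
$$x\leftarrow x-\tfrac13\,(Q(x)+\lambda I)^{-1}\nabla\Phi_\lambda(x).$$

Line stability gives no control over the length of a Newton step from a poor starting point. We therefore begin with heavy regularization and relax it gradually, so that each subproblem starts close to its solution.

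> **Algorithm 2: Path-following oracle**
>
> **Input:** $y\in\mathcal A$ and $\lambda',m>0$.
> 1. Set $x=y$. Set $\lambda=2^j\lambda'$ for the least integer $j\ge0$ with $\lambda\ge4\|\nabla f(y)\|/m$.
> 2. While $\lambda>\lambda'$ and $\|x-y\|<3m/2$: halve $\lambda$, then take $\lceil42\kappa\rceil$ Newton steps on $\Phi_\lambda$.
> 3. While $\|\nabla\Phi_\lambda(x)\|>\lambda m/2$: take a Newton step on $\Phi_\lambda$.
>
> **Return** $(x,\lambda)$.

**Theorem 2.** *If $f$ is $(3m,\lambda')$-line-stable, then Algorithm 2 is a $(\lambda',m)$-oracle. If $\|\nabla f\|\le G$ and $\nabla^2f\preceq LI$ on $B(y,7m)$, it takes*
$$O\Big(\kappa\log\Big(2+\frac L{\lambda'}+\frac G{\lambda'm}\Big)\Big)$$
*Newton steps.*

### 3.3 Spectral functions are line-stable

We use two published theorems. In both, $A$ and $B$ are real symmetric matrices, which need not commute.

**Fact 1 (Heinävaara [13]).** *For $1\le p<\infty$ there are a positive measure $\nu$ and real functions $a,b\in L_p(\nu)$ such that $\|sA+tB\|_p^p=\int|sa+tb|^p\,d\nu$ for all $s,t\in\mathbb R$.*

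**Fact 2 (Stahl [26]).** *There is a positive measure $\nu$ on $[\lambda_{\min}(B),\lambda_{\max}(B)]$ such that $\operatorname{tr}e^{A+tB}=\int e^{ta}\,d\nu(a)$ for all $t\in\mathbb R$.*

Fact 2 is the former Bessis–Moussa–Villani conjecture. It is usually stated for semidefinite $B$, and shifting $B$ by a multiple of $I$ gives this form.

For $\mu>0$ define the softmax functions
$$S_\mu(X)=\mu\ln\operatorname{tr}e^{X/\mu},\qquad \bar S_\mu(X)=\mu\ln\operatorname{tr}\big(e^{X/\mu}+e^{-X/\mu}\big).$$
They satisfy $0\le S_\mu-\lambda_{\max}\le\mu\ln n$ and $0\le\bar S_\mu-\|\cdot\|_\infty\le\mu\ln(2n)$.

**Proposition 1.**

1. *For $p>2$ and every $r>0$, the function $\|\cdot\|_p^p$ is $(r,p^pr^{p-2})$-line-stable. One may take $Q(X)[Z,Z]=2p(p-1)\operatorname{tr}(|X|^{p-2}Z^2)$ and $\kappa=4(p-1)$.*
2. *Both $S_\mu$ and $\bar S_\mu$ are $(\mu/2,0)$-line-stable. Their gradients have norm at most $1$, and their Hessians are at most $I/\mu$.*

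For the softmax functions we use the exact Hessian, so $\kappa=1$. By (3), it is a form of type (2) minus a rank-one term, which the Sherman–Morrison formula handles with one extra solve. Projection onto $\mathcal L$ is the solve with $\omega\equiv1$. In all cases, therefore, a Newton step costs $O(1)$ solves and eigendecompositions.

Appendix B proves Theorem 2 and Proposition 1.

## 4 Complexity bounds

Let $\mathrm{OPT}$ denote the optimal value of the problem at hand. The proofs for this section are in Appendix C.

**Theorem 3 (Schatten norms).** *For $1<p<\infty$ and $0<\epsilon\le1/4$, one can find $X\in\mathcal A$ with $\|X\|_p\le(1+\epsilon)\mathrm{OPT}$ using $O_p\big(n^{\theta(p)}\log^2(n/\epsilon)\big)$ solves.*

For $p>2$, each system is a reweighted least-squares problem with quadratic part $\operatorname{tr}(WZ^2)$ for some $W\succ0$. For $p<2$, the same holds over the dual affine space.

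**Theorem 4 (Largest eigenvalue).** *Let $F(X)=\lambda_{\max}(X)+\langle C,X\rangle$. Suppose we are given $X_0\in\mathcal A$ and $R$ such that $F$ has a minimizer over $\mathcal A$ within distance $R$ of $X_0$. For $\epsilon>0$, put $\varrho=2+R\ln n/\epsilon$. One can find $X\in\mathcal A$ with $F(X)\le\mathrm{OPT}+\epsilon$ using $O(\varrho^{2/3}\log^2\varrho)$ solves.*

**Theorem 5 (Operator and nuclear norms).** *For $p\in\{1,\infty\}$ and $0<\epsilon\le1/4$, one can find $X\in\mathcal A$ with $\|X\|_p\le(1+\epsilon)\mathrm{OPT}$ using $O\big(n^{1/3}\epsilon^{-2/3}\log^4(n/\epsilon)\big)$ solves.*

Because the analysis looks at one line at a time, it extends beyond matrices. A homogeneous polynomial $h$ of degree $n$ is *hyperbolic* in direction $e$ if $h(e)\ne0$ and $t\mapsto h(te-x)$ has only real roots $\xi_1(x),\dots,\xi_n(x)$ for every $x$.

**Corollary 1 (Hyperbolic polynomials).** *Suppose the quadratic form $\|z\|^2=\sum_i\xi_i(z)^2$ is positive definite on $\mathcal L$. Then Theorem 4 holds with $\max_i\xi_i$ in place of $\lambda_{\max}$, where we count Newton steps for regularizations of $\mu\ln\sum_ie^{\xi_i/\mu}$.*

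## Appendix A: Proof of Theorem 1

### A.1 Potential decrease

Let $E_t=f(x_t)-f(u)$ and
$$\Psi_t=E_t+\frac{\tau^2\lambda'}2\|v_t-u\|^2=E_t+\frac{\Delta}{R^2}\|v_t-u\|^2 .$$
Fix $t$, drop it from the subscripts of $y,\tilde x,\lambda,\gamma$, and write $g=\nabla f(\tilde x)$. By convexity,
$$f(\tilde x)-f(u)-(1-\tau)E_t\le\langle g,\tilde x-(1-\tau)x_t-\tau u\rangle=\langle g,\tilde x-y\rangle+\tau\langle g,v_t-u\rangle .$$
Convexity also gives $E_{t+1}\le(1-\gamma)E_t+\gamma(f(\tilde x)-f(u))$. Hence
$$E_{t+1}\le(1-\gamma\tau)E_t+\gamma\langle g,\tilde x-y\rangle+\gamma\tau\langle g,v_t-u\rangle .$$
The update of $v_t$ and the identity $\gamma=\lambda'/\lambda$ give
$$\frac{\tau^2\lambda'}2\big(\|v_{t+1}-u\|^2-\|v_t-u\|^2\big)=-\gamma\tau\langle g,v_t-u\rangle+\frac\gamma{2\lambda}\|g\|^2 .$$
By property (a),
$$\langle g,\tilde x-y\rangle+\frac{\|g\|^2}{2\lambda}=\frac{\|g+\lambda(\tilde x-y)\|^2}{2\lambda}-\frac\lambda2\|\tilde x-y\|^2\le\frac\lambda2\Big(\frac{m^2}4-\|\tilde x-y\|^2\Big).$$
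Combining the last three displays yields
$$\Psi_{t+1}\le\Psi_t-\gamma\tau E_t+\frac{\lambda'}2\Big(\frac{m^2}4-\|\tilde x-y\|^2\Big). \tag{4}$$

### A.2 Completing the proof

Suppose $E_t>\Delta/8$ for all $t\le T$. Note that $\lambda'm^2=\tau\Delta/2$.

- If $\gamma_t=1$, then (4) gives $\Psi_{t+1}\le\Psi_t-\tau\Delta/8+\tau\Delta/16$.
- If $\gamma_t<1$, then (4) and property (c) give $\Psi_{t+1}\le\Psi_t-3\tau\Delta/16$.

Thus $\Psi_T\le2\Delta-T\tau\Delta/16\le0$, contradicting $E_T>0$.

For the second claim, let $b_t=\max\{\|x_t-x_0\|,\|v_t-x_0\|\}$. Properties (a) and (b) give $\|\nabla f(\tilde x_t)\|\le8\lambda_tm$, so $\|v_{t+1}-v_t\|\le8m/\tau$. Also $\|y_t-x_0\|\le b_t$, so $\|x_{t+1}-x_0\|\le b_t+7m$. By induction, $b_t\le8mt/\tau$. Since $T\le33/\tau$, every point of $B(y_t,7m)$ with $t<T$ is within $8mT/\tau\le132R/\sqrt\tau$ of $x_0$. ∎

## Appendix B: Proofs for Section 3

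Let $x_\lambda$ minimize $\Phi_\lambda$, and let $\mathrm{gap}_\lambda(x)=\Phi_\lambda(x)-\Phi_\lambda(x_\lambda)$. Strong convexity gives
$$\|x-x_\lambda\|^2\le2\,\mathrm{gap}_\lambda(x)/\lambda. \tag{5}$$

### B.1 One Newton step

**Lemma 1.** *Let $f$ be $(r,\rho)$-line-stable, and let $\lambda>0$ satisfy $\lambda\ge\rho$. If $\mathrm{gap}_\lambda(x)\le\lambda r^2/2$, then a Newton step multiplies $\mathrm{gap}_\lambda$ by at most $1-1/(9\kappa)$.*

*Proof.* Write $H=\nabla^2\Phi_\lambda(x)$, $g=\nabla\Phi_\lambda(x)$ and $P=Q(x)+\lambda I$, so that $H\preceq P\preceq\kappa H$.

Let $\|z\|\le r$ and $t\in(0,1]$. Apply Definition 2 to the pairs $(x,tz)$ and $(x+tz,-tz)$, and divide by $t^2$. Since $\rho\le\lambda$,
$$\tfrac13H[z,z]\le\nabla^2\Phi_\lambda(x+tz)[z,z]\le3H[z,z].$$
Taylor's formula then gives
$$\frac1{6\kappa}P[z,z]\le\Phi_\lambda(x+z)-\Phi_\lambda(x)-\langle g,z\rangle\le\frac32P[z,z]. \tag{6}$$

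Put $N=\langle g,P^{-1}g\rangle$, and assume $g\ne0$. By (5), the vector $z=x_\lambda-x$ has norm at most $r$. The left side of (6) therefore gives
$$\mathrm{gap}_\lambda(x)\le\max_z\Big\{-\langle g,z\rangle-\frac{P[z,z]}{6\kappa}\Big\}=\frac{3\kappa}2N .$$

Let $s=-P^{-1}g/3$ be the step, and let $\beta=\min\{1,r/\|s\|\}$. The right side of (6) gives
$$\Phi_\lambda(x+\beta s)\le\Phi_\lambda(x)-\beta N/3+\beta^2N/6\le\Phi_\lambda(x)-\beta N/6 .$$
Now $N=9P[s,s]\ge9\lambda\|s\|^2$. If $\beta<1$, the decrease would be at least $\frac32\lambda r\|s\|>\lambda r^2/2$, which exceeds the gap. Hence $\beta=1$, and the step decreases $\Phi_\lambda$ by at least $N/6\ge\mathrm{gap}_\lambda(x)/(9\kappa)$. ∎

### B.2 Proof of Theorem 2

We apply Lemma 1 with $r=3m$. It is valid whenever $\lambda\ge\lambda'$ and the gap is at most $\frac92\lambda m^2$.

**Invariant.** We claim that at every test of the loop in step 2,
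$$\mathrm{gap}_\lambda(x)\le\lambda m^2/32,\qquad\text{and hence}\qquad\|x-x_\lambda\|\le m/4. \tag{7}$$
Initially, $\mathrm{gap}_\lambda(y)\le\|\nabla f(y)\|^2/(2\lambda)\le\lambda m^2/32$.

Suppose (7) holds and the loop continues. Then $\|x_\lambda-y\|\le7m/4$. For any point $w$,
$$\Phi_{\lambda/2}(w)\ge\Phi_\lambda(x_\lambda)+\frac\lambda2\|w-x_\lambda\|^2-\frac\lambda4\|w-y\|^2\ge\Phi_\lambda(x_\lambda)-\frac\lambda2\|x_\lambda-y\|^2 .$$
Since $\Phi_{\lambda/2}(x)\le\Phi_\lambda(x)$, we obtain
$$\mathrm{gap}_{\lambda/2}(x)\le\Big(\frac1{32}+\frac{49}{32}\Big)\lambda m^2=\frac{25}8\cdot\frac\lambda2\,m^2. \tag{8}$$
Lemma 1 applies. The next $\lceil42\kappa\rceil$ steps multiply the gap by at most $e^{-42/9}<1/100$, which restores (7). Step 3 only decreases the gap, so (7) also holds throughout that step.

**Properties (a)–(c).** Property (a) is the stopping rule of step 3.

After a halving, (5) and (8) show that all iterates at the new level lie within $5m/2$ of the new minimizer. The first of them is within $3m/2$ of $y$. Hence the minimizer and all these iterates lie within $13m/2$ of $y$. At the initial level, (7) puts them within $m/2$ of $y$. This proves (b).

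If the returned $\lambda$ exceeds $\lambda'$, step 2 ended with $\|x-y\|\ge3m/2$. By (7), $\|x_\lambda-y\|\ge5m/4$, and so the final point is at distance at least $m$ from $y$. This proves (c).

**Cost.** Step 2 halves $\lambda$ at most $\log_2(1+8G/(\lambda'm))$ times. After $k$ iterations of step 3,
$$\|\nabla\Phi_\lambda(x)\|\le(L+\lambda)\|x-x_\lambda\|\le(L+\lambda)\frac m4\,e^{-k/(18\kappa)} .$$
So step 3 stops after $O(\kappa\log(2+L/\lambda'))$ iterations. ∎

### B.3 Proof of Proposition 1

**Part 1.** Apply Fact 1 to $X$ and $Z$, and let $\phi(t)=\|X+tZ\|_p^p$. Since $a,b\in L_p(\nu)$ and $p>2$, dominated convergence gives
$$\phi''(t)=p(p-1)\int|a+tb|^{p-2}b^2\,d\nu .$$
For $k>0$ and real $a,b$,
$$|a+b|^k\le e|a|^k+(k+1)^k|b|^k .$$
Indeed, the first term suffices when $|b|\le|a|/k$, and the second suffices otherwise. Taking $k=p-2$ gives
$$\phi''(1)\le e\,\phi''(0)+p^p\|Z\|_p^p\le3\phi''(0)+p^p\|Z\|^p ,$$
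which is the claimed stability.

For the claim about $Q$, let $w_i=|\xi_i|^{p-2}$, and let $\omega_{ij}$ be the quotient in (3) for $\varphi=|\cdot|^p$. Assume $|\xi_i|\ge|\xi_j|$.

- The mean value theorem gives $\omega_{ij}\le p(p-1)w_i$.
- If $\xi_i$ and $\xi_j$ have the same sign, then $\omega_{ij}\ge pw_i$.
- Otherwise $\omega_{ij}=p(|\xi_i|^{p-1}+|\xi_j|^{p-1})/(|\xi_i|+|\xi_j|)\ge pw_i/2$.

Therefore $\omega_{ij}\le p(p-1)(w_i+w_j)\le4(p-1)\omega_{ij}$. The middle quantities are exactly the weights of $Q(X)$.

**Part 2.** By Fact 2,
$$S_\mu(X+tZ)=\mu\ln\int e^{ta/\mu}\,d\nu(a)$$
for a positive measure $\nu$ on $[-\|Z\|_\infty,\|Z\|_\infty]$. Let $\nu_t$ be the probability measure proportional to $e^{ta/\mu}d\nu$. The first derivative in $t$ is the mean of $\nu_t$, and the second is $\operatorname{Var}(\nu_t)/\mu$. Since $\|Z\|_\infty\le\|Z\|$, the gradient and Hessian bounds follow.

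If $\|Z\|\le\mu/2$, then $d\nu_1/d\nu_0\le e^{2\|Z\|_\infty/\mu}\le e$. A variance is the minimum over $c$ of the mean of $(a-c)^2$, so $\operatorname{Var}(\nu_1)\le e\operatorname{Var}(\nu_0)$.

For $\bar S_\mu$, apply the same argument to $\mathrm{diag}(X,-X)$ and $\mathrm{diag}(Z,-Z)$. ∎

## Appendix C: Proofs for Section 4

For the norm problems, let $X_0$ be the point of $\mathcal A$ with least Frobenius norm, which costs one solve. If $X_0=0$ or $p=2$, it is optimal, so we exclude these cases. Since $X_0\perp\mathcal L$, we have $\|X-X_0\|\le\|X\|$ for all $X\in\mathcal A$.

### C.1 Proof of Theorem 3 for $p>2$

Let $f=\|\cdot\|_p^p$, with minimizer $X_\star$ and minimum $f_\star$. Put $D=n^{1/2-1/p}$, so that $\|Z\|_p\le\|Z\|\le D\|Z\|_p$. Rescale so that $f(X_0)=1$. Then $1\le\|X_0\|\le\|X_\star\|\le D\cdot\mathrm{OPT}$, so $f_\star\ge D^{-p}$.

**Distance to the optimum.** The Clarkson–McCarthy inequality [21], which also follows from Fact 1, states
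$$\Big\|\frac{X+X_\star}2\Big\|_p^p+\Big\|\frac{X-X_\star}2\Big\|_p^p\le\frac{f(X)+f_\star}2 .$$
For $X\in\mathcal A$ the first term is at least $f_\star$. Hence
$$f(X)-f_\star\le\Delta\quad\Longrightarrow\quad\|X-X_\star\|\le2D\Delta^{1/p}. \tag{9}$$

**Restarts.** For $k=0,1,\dots$, run Algorithm 1 from the previous output (from $X_0$ when $k=0$), with Algorithm 2 as its oracle and
$$\Delta=8^{-k},\qquad R=2D\Delta^{1/p},\qquad\tau=(3pD)^{-2p/(3p-2)} .$$
The stability hypothesis of Theorem 2 holds by Proposition 1, because
$$\frac{p^p(3m)^{p-2}}{\lambda'}=\frac{p^p(3/2)^{p-2}R^p\,\tau^{(3p-2)/2}}{2\Delta}\le(3pD)^p\,\tau^{(3p-2)/2}=1 .$$
By (9), Theorem 1 and induction, run $k$ ends with error at most $8^{-k-1}$. After $O_p(\log(n/\epsilon))$ runs the error is at most $\epsilon D^{-p}\le\epsilon f_\star$, which suffices.

**Cost.** Each run makes $O(1/\tau)=O_p(n^{(p-2)/(3p-2)})$ oracle calls. It starts from a point with $f\le1$, and so with operator norm at most $1$. By Theorem 1, all balls $B(y_t,7m)$ consist of matrices of operator norm $O_p(n)$. On them we may take $G,L=O_p(n^{p})$.

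Moreover, $\lambda'\ge\Delta/(2n)$ and $m\ge\Delta^{1/p}\tau^{3/2}$. Theorem 2 thus bounds each call by $O_p(\log(n/\epsilon))$ Newton steps. Multiplying the three counts proves the claim. ∎

### C.2 Duality, and Theorem 3 for $p<2$

Let $1\le p<2$ and $1/p+1/q=1$. Rescale so that $\|X_0\|=1$. Define
$$\mathcal L'=(\mathcal L\oplus\mathbb RX_0)^\perp,\qquad\mathcal A'=X_0+\mathcal L',$$
and let $\Pi'$ be the orthogonal projection onto $\mathcal L'$. For $X\in\mathcal A$ and $Y\in\mathcal A'$ we have $\langle X,Y\rangle=1$. Hölder's inequality then gives $\mathrm{OPT}\ge1/\|Y\|_q$.

**Solves over $\mathcal L'$.** Each costs two solves over $\mathcal L$. Let $\Omega$ be the operator of the quadratic form in (2). Its inverse has the same form, with weights $1/\omega_{ij}$. The solution over $\mathcal L'$ is
$$Z=-\Omega^{-1}(M+\ell+\beta X_0)$$
for some $\ell\in\mathcal L$ and $\beta\in\mathbb R$. For fixed $\beta$, the condition $Z\perp\mathcal L$ determines $\ell$ through a solve with $\Omega^{-1}$. The dependence on $\beta$ is affine, so two solves determine it. We then choose $\beta$ so that $Z\perp X_0$.

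**Lemma 2.** *Let $0<\epsilon\le1/4$. Suppose $Y\in\mathcal A'$ and a symmetric matrix $J$ satisfy*
$$\|J\|_p\le1,\qquad\langle J,Y\rangle\ge(1-\epsilon)\|Y\|_q,\qquad\|\Pi'J\|\le\epsilon/\sqrt n .$$
*Let $\beta=\langle J-\Pi'J,Y\rangle$. Then $X=(J-\Pi'J)/\beta$ lies in $\mathcal A$, and $\|X\|_p\le(1+6\epsilon)\mathrm{OPT}$.*

*Proof.* Since $\|Y\|\le\sqrt n\|Y\|_q$, we have $\beta\ge(1-2\epsilon)\|Y\|_q>0$. The matrix $J-\Pi'J$ lies in $\mathcal L\oplus\mathbb RX_0$, and pairing it with $Y$ shows that its $X_0$-coefficient is $\beta$. Thus $X\in\mathcal A$. Finally, $\|\Pi'J\|_p\le\sqrt n\|\Pi'J\|\le\epsilon$, so
$$\|X\|_p\le\frac{1+\epsilon}{(1-2\epsilon)\|Y\|_q}\le(1+6\epsilon)\mathrm{OPT}.\qquad∎$$

Now let $1<p<2$. Run the method of Appendix C.1 on $f=\|\cdot\|_q^q$ over $\mathcal A'$, reaching a point $Y$ with error at most $\Delta$. Set
$$J=\frac{\operatorname{sign}(Y)|Y|^{q-1}}{\|Y\|_q^{q-1}} .$$
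Then $\|J\|_p=1$ and $\langle J,Y\rangle=\|Y\|_q$. The matrix $J$ is invariant under positive scaling of $Y$, so we may estimate it in the normalization of Appendix C.1.

In that normalization, $Y$ and the minimizer $Y_\star$ have operator norm at most $1$, and $\|Y\|_q\ge n^{-1/2}$. The gradient of $f$ within $\mathcal L'$ vanishes at $Y_\star$. By (3), it is $q(q-1)$-Lipschitz on the segment from $Y_\star$ to $Y$. Together with (9), this gives
$$\|\Pi'J\|\le2q\,n^{q/2}\Delta^{1/q}.$$
So $O_p(\log(n/\epsilon))$ runs achieve $\|\Pi'J\|\le\epsilon/(6\sqrt n)$. Lemma 2 with accuracy $\epsilon/6$ finishes the proof, since $(q-2)/(3q-2)=\theta(p)$. ∎

### C.3 Proofs of Theorems 4 and 5

**Lemma 3.** *Let $f$ be $(r,0)$-line-stable, with $\|\nabla f\|\le G$, $\nabla^2f\preceq LI$ and $f_\star=\inf f>-\infty$. Suppose we are given $x_0$ and $R,\delta>0$ such that some $u$ satisfies $\|u-x_0\|\le R$ and $f(u)\le f_\star+\delta$. Then one can find $x$ with $f(x)\le f_\star+4\delta$ in*
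$$O\big((1+R/r)^{2/3}\log^2\Gamma\big)$$
*Newton steps with $\kappa=1$, where $\Gamma=2+R/r+(GR+LR^2)/\delta$.*

*Proof.* Let $\sigma_k=2^{-k}(GR+\delta)/R^2$ and $f_k=f+\frac{\sigma_k}2\|\cdot-x_0\|^2$. We construct points $z_k$ satisfying
$$f_k(z_k)\le f_\star+2\sigma_kR^2. \tag{10}$$
This implies $\|z_k-x_0\|\le2R$. The point $z_0=x_0$ satisfies (10), because $f(x_0)\le f(u)+GR$.

Suppose $\sigma:=\sigma_{k+1}\ge\delta/R^2$. By (10), $f_{k+1}(z_k)-f_{k+1}(u)\le4\sigma R^2$, and also $\|z_k-u\|\le3R$. Run Algorithm 1 on $f_{k+1}$ from $z_k$, with error bound $4\sigma R^2$, distance bound $3R$ and
$$\tau=\min\{1,(2r/(9R))^{2/3}\}.$$
Then $3m\le r$, so Theorem 2 applies. By Theorem 1, the output satisfies
$$f_{k+1}(z_{k+1})\le f_{k+1}(u)+\sigma R^2/2\le f_\star+\delta+\sigma R^2 ,$$
which gives (10) for $k+1$.

After $O(\log\Gamma)$ runs we have $\sigma_{k+1}<\delta/R^2$. At that point (10) gives $f(z_k)\le f_\star+4\delta$.

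In each run, $\lambda'\ge8\sigma/9$ and $m=\frac32R\tau^{3/2}$. On the ball given by Theorem 1, the Hessian of $f_{k+1}$ is at most $(L+\sigma)I$, and its gradient has norm at most $G+398\sigma R/\sqrt\tau$. Hence each of the $O(1/\tau)$ oracle calls takes $O(\log\Gamma)$ steps. ∎

**Proof of Theorem 4.** Let $Z$ be the projection of $C$ onto $\mathcal L$. For $t>0$,
$$F(X_0-tZ)\le F(X_0)+t(\|Z\|-\|Z\|^2).$$
Since $F$ is bounded below, $\|Z\|\le1$.

Put $\delta=\epsilon/5$, $\mu=\delta/\ln n$ and $f=S_\mu+\langle C,\cdot\rangle$, so that $F\le f\le F+\delta$. By Proposition 1, Lemma 3 applies with $r=\mu/2$, $G=2$, $L=1/\mu$, and $u$ the assumed minimizer of $F$. Its output satisfies $F(X)\le f_\star+4\delta\le\mathrm{OPT}+\epsilon$. Finally, $1+R/r=O(\varrho)$ and $\Gamma=O(\varrho^2)$. ∎

**Proof of Theorem 5 for $p=\infty$.** We have $\mathrm{OPT}\le\|X_0\|_\infty\le\sqrt n\,\mathrm{OPT}$. So one of the values $s=2^{-j}\|X_0\|_\infty$, with $0\le j\le\log_2\sqrt n$, lies in $[\mathrm{OPT},2\,\mathrm{OPT}]$.

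For that value, a minimizer lies within $R=\sqrt n\,s$ of $X_0$. Apply Lemma 3 to $\bar S_\mu$, with $\delta=\epsilon s/10$ and $\mu=\delta/\ln(2n)$. The output has operator norm at most $\mathrm{OPT}+5\delta\le(1+\epsilon)\mathrm{OPT}$. The cost is
$$O\big(n^{1/3}\epsilon^{-2/3}\log^{2/3}n\,\log^2(n/\epsilon)\big)$$
solves. We try every $j$, stop each attempt at this budget, and keep the best point found. ∎

**Proof of Theorem 5 for $p=1$.** Use the notation of Appendix C.2, and let $\mathrm{OPT}'=\min_{\mathcal A'}\|\cdot\|_\infty$. The case $p=\infty$ provides a value $s\in[\mathrm{OPT}',2\,\mathrm{OPT}']$. Let $f=\bar S_\mu$ with $\mu=\epsilon s/(2\ln(2n))$, so that $\mu\ln(2n)\le\epsilon\,\mathrm{OPT}'$.

The function $f$ has a minimizer $u$ over $\mathcal A'$, and $\|u\|_\infty\le(1+\epsilon)\mathrm{OPT}'\le2s$. Since $X_0\perp\mathcal L'$, it follows that $\|u-X_0\|\le2\sqrt n\,s$. Apply Lemma 3 with $R=2\sqrt n\,s$ and $\delta=\mu\epsilon^2/(8n)$, obtaining $Y$. Let
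$$J=\frac{e^{Y/\mu}-e^{-Y/\mu}}{\operatorname{tr}(e^{Y/\mu}+e^{-Y/\mu})}$$
be the gradient of $f$ at $Y$ in the full matrix space. It meets the three conditions of Lemma 2:

- $\|J\|_1\le1$, directly from the formula.
- By convexity, $\langle J,Y\rangle\ge f(Y)-f(0)\ge\|Y\|_\infty-\mu\ln(2n)\ge(1-\epsilon)\|Y\|_\infty$.
- By $1/\mu$-smoothness, $\|\Pi'J\|^2\le2(f(Y)-f(u))/\mu\le\epsilon^2/n$.

Lemma 2 gives a $(1+6\epsilon)$-approximation, and we replace $\epsilon$ by $\epsilon/6$. The cost is within the stated bound, because $R/r=O(\sqrt n\log n/\epsilon)$ and $\log\Gamma=O(\log(n/\epsilon))$. ∎

### C.4 Proof of Corollary 1

Lewis, Parrilo and Ramana [17], building on the Helton–Vinnikov theorem, prove the following. A degree-$n$ polynomial in $(t,s,s')$ that is hyperbolic in direction $(1,0,0)$ and equals $1$ there has the form $\det(tI-sA-s'B)$, with $A,B$ real symmetric $n\times n$ matrices.

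Apply this to $h(te-sx-s'z)/h(e)$. It shows that the numbers $\xi_i(sx+s'z)$ are the eigenvalues of $sA+s'B$. In particular, $\|z\|=\|B\|$.

The function $\sum_ie^{\xi_i(x)/\mu}$ is smooth, since locally it equals
$$\frac1{2\pi\mathrm i}\oint e^{t/\mu}\,\frac{\partial_th(te-x)}{h(te-x)}\,dt .$$
On each line, $\mu\ln\sum_ie^{\xi_i/\mu}$ coincides with a matrix softmax. It is therefore convex and satisfies part 2 of Proposition 1. The bound on the linear term in the proof of Theorem 4 also involves only one line. The rest of that proof applies unchanged. ∎
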